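\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\hGm}{\widehat{\mathbb{G}}_m}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\tmf}{\mathit{tmf}}
\newcommand{\Tmf}{\mathit{Tmf}}
\newcommand{\mmf}{\mathit{mmf}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\Gast}{\Gamma_\star}
\newcommand{\LK}{L_{K(1)}}
\newcommand{\sslash}{/\kern-0.2em/}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Rea}{Re}
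\DeclareMathOperator{\SH}{SH}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\Tot}{Tot}

\begin{document}

\title{Motivic modular forms over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a motivic $E_\infty$-ring over $\Spec\Z$ whose Betti realization
is $\tmf$ and whose mod $2$ cohomology over every base scheme is
$A\sslash A(2)$. This proves a conjecture of Gheorghe, Isaksen, Krause, and
Ricka.
\end{abstract}

\maketitle

\section{Introduction}

A motivic modular forms spectrum is a motivic lift of $\tmf$ whose mod $2$
cohomology is
\[
A\sslash A(2)=A/A(\Sq^1,\Sq^2,\Sq^4),
\]
where $A$ is the motivic Steenrod algebra. Such a spectrum turns the
cohomology of $A(2)$ into the $E_2$-page of an Adams spectral sequence, which
can then be compared with that of the sphere. Gheorghe, Isaksen, Krause, and
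Ricka \cite{GIKR} built a $2$-complete example $\Gast\tmf$ over $\C$, and they
conjectured that examples exist over all smooth bases
\cite[Conjecture 1.1]{GIKR}. We prove this with no condition on the base. Our
example is an $E_\infty$-ring, and it is defined integrally.

\begin{thm}\label{thm:main}
There is a cellular $E_\infty$-ring $\mmf$ in $\SH(\Z)$ with the following
properties, where $\mmf_S$ denotes its pullback to a scheme $S$.
\begin{enumerate}
\item For every scheme $S$, the mod $2$ motivic cohomology of $\mmf_S$ is
$A\sslash A(2)$ as a module over the Steenrod algebra $A$ of $S$.
\item The complex Betti realization of $\mmf$ is the $E_\infty$-ring $\tmf$,
and realization induces an isomorphism $MGL_{2*,*}\mmf\cong MU_{2*}\tmf$.
\item The cellular $2$-completion of $\mmf$ is built from $(2,\eta)$-complete
spheres, one for each element of a basis of $A\sslash A(2)$.
\item The cellular $(2,\eta)$-completion of $\mmf_\C$ is the $E_\infty$-ring
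$\Gast\tmf$.
\end{enumerate}
\end{thm}

For example, Emming's computation of the cohomology of $\R$-motivic $A(2)$
\cite{Emming} is the Adams $E_2$-page of $\mmf_\R$. On the way to Theorem
\ref{thm:main}, we obtain a motivic form of the Goerss--Hopkins--Miller
theorem. Let $\Mbar$ be the compactified moduli stack of elliptic curves.

\begin{thm}\label{thm:sheaf}
There is a sheaf of cellular $E_\infty$-rings over $\Z$ on the \'etale site of
$\Mbar$ whose value on an affine $U$ is the motivic Landweber exact spectrum
associated to $\bigoplus_n\Gamma(U,\omega^n)$.
\end{thm}

A preprint of Ricka \cite{Ricka} proposed a motivic modular forms spectrum
over $\R$. The more recent papers \cite{Emming} and \cite[Section 6]{Morris}
regard the problem as open, over $\R$ and over fields other than $\C$
respectively, and \cite{Morris} asks for a solution that is stable under base
change. The individual spectra in Theorem \ref{thm:sheaf} are due to Naumann,
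Spitzweck, and {\O}stv{\ae}r \cite{NSO}. Mazel-Gee \cite{MG} constructed
$E_\infty$-structures on motivic Morava $E$-theories.

Our construction has two steps. We first show that the spectral moduli stack
of elliptic curves is flat over that of formal groups, using Lurie's
deformation theory \cite{EC2}. Periodic algebraic cobordism carries a spectral
formal group, so descent produces a motivic version $T$ of $\Tmf$. We then cut
$T$ down to a connective object. This uses the gap in $\pi_*\Tmf$, which is
only visible after realization. We therefore truncate the realization of $T$,
pull back to $T$, and take a connective cover for the Chow $t$-structure.

The real place causes a difficulty in the second step. The required
$C_2$-equivariant form of $\tmf$ is not the connective cover of a Borel
spectrum. We obtain its geometric fixed points by modifying $\tmf^{tC_2}$
$K(1)$-locally along the Tate-valued Frobenius.

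Several ideas come from elsewhere. Recovering motivic spectra by truncating
realizations is the method of \cite{GIKR}, developed further in \cite{BHS},
\cite{BKWX}, and \cite{BBX}. Our realization functor is modeled on the
description of $\Z[1/p]$ in \cite{DF} and \cite{BO}. The use of a Tate square
for equivariant $\tmf$ appears in \cite{Ricka}, whose results we do not use.
Combining the gap with a finite complex follows Mathew \cite{Mathew}. Our
treatment of the cusp is close to that of Davies and Linskens \cite{DL}.
Finally, we rely on the recent preprint of Bachmann and Hopkins \cite{BH} for
the Hopkins--Morel isomorphism over $\Z$ (Theorem \ref{thm:BH}).

\subsection{Organization}
Section \ref{sctn:cell} collects facts about cellular spectra over $\Z$.
Section \ref{sctn:sheaf} proves Theorem \ref{thm:sheaf}, and Section
\ref{sctn:T} studies the global sections. Section \ref{sctn:real} carries out
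the truncation after realization. We define $\mmf$ in Section \ref{sctn:mmf}.
In Section \ref{sctn:compare}, we compare it with $\Gast\tmf$ and compute its
cohomology.

\subsection{Notation and conventions}
We write $\calC$ for the $\infty$-category of cellular motivic spectra over
$\Z$. Limits and completions of cellular spectra are formed in the cellular
category. A bidegree $(s,w)$ has \emph{weight} $w$, \emph{coweight} $s-w$, and
\emph{Chow degree} $s-2w$.

The $E_\infty$-rings $H\Z$ and $H=H\Z/2$ are those of Spitzweck \cite{Spi18}.
Over a scheme $S$ we use their pullbacks, and $A=H^{*,*}H$. The Lazard ring is
$L=\Z[x_1,x_2,\ldots]$, and $\Sph$ is the classical sphere spectrum.

Complex Betti realization is denoted $r$, and $C_2$-equivariant Betti
realization is denoted $\Rea$. The latter takes $H\Z$ to $H\underline{\Z}$
\cite{HO}. For a $C_2$-spectrum $Z$, we write $\Phi Z$ for the geometric fixed
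points and $Z^h=F(EC_{2+},Z)$ for the Borel completion.

We use these facts about $\tmf$; see \cite{tmfbook} and \cite{Mathew}. The
groups $\pi_k\Tmf$ vanish for $-21<k<0$. The stack of cubic curves is affine
over the stack $M_{fg}$ of formal groups, and it corresponds to the comodule
algebra $MU_*\tmf$, which is even and torsion-free. Its open substack $\Mbar$
is flat over $M_{fg}$, and is the union of the loci where $c_4$ and $\Delta$
are invertible.

\section{Cellular spectra over $\Z$}\label{sctn:cell}

Away from the residue characteristics, the following theorem is contained in
\cite{Hoyois} and \cite{Spi18}.

\begin{thm}[Bachmann--Hopkins \cite{BH}]\label{thm:BH}
Over any scheme, $MGL/(x_1,x_2,\ldots)$ is equivalent to $H\Z$, and
$H\wedge H$ is the free $H$-module on the usual Milnor monomials in the
$\tau_i$ and $\xi_i$.
\end{thm}

The tame symbol $K^M_n(\Q)\to\bigoplus_pK^M_{n-1}(\F_p)$ is onto, so the
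localization sequence shows that $H^{i,n}(\Z;\Z)=0$ for $i>n$. Thus
$\pi_{*,*}H\Z$ lies in weights $\leq0$ and coweights $\geq0$. It vanishes in
negative Chow degrees, and it is $\Z$ and $\Z/2$ in Chow degrees $0$ and $1$.

\subsection{Slices}
Let $\calP_n\subset\calC$ be generated under colimits and extensions by the
spheres $S^{2j,j}$ with $j\geq n$. By stable connectivity \cite{Dru}, there is
a constant $c$ such that objects of $\calP_n$ have homotopy in coweights
$\geq n-c$. This gives the convergence of all the slice towers below.

Let $f_n$ be the colocalization onto the localizing subcategory generated by
the spheres of weight $\geq n$, and let $s_n=f_n/f_{n+1}$. By Theorem
\ref{thm:BH}, the filtration of $MGL$ by monomials in the $x_i$ \cite{Spi10}
gives
\begin{equation}\label{eq:MGL}
f_nMGL\in\calP_n,\qquad s_nMGL\simeq\Sigma^{2n,n}H\Z\otimes L_n.
\end{equation}
So $\pi_{*,*}MGL$ vanishes in negative Chow degrees. In Chow degree $0$ it is
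a quotient of $L$, and Betti realization shows that it equals $L$.

\begin{lemma}\label{lem:slice}
If the weight $n$ homotopy of $s_nZ$ is a torsion-free group $N$ in a single
degree $d$, then $s_nZ\simeq\Sigma^{d,n}H\Z\otimes N$.
\end{lemma}

\begin{proof}
The spectrum $s_nZ$ has no homotopy in weights $>n$, and the cofiber of the
unit of $H\Z$ has cells of positive weight. So the evident map
$S^{d,n}\otimes N\to s_nZ$ extends over $\Sigma^{d,n}H\Z\otimes N$. The
extension is an isomorphism on homotopy in weights $\geq n$, and both sides
are built from spheres of these weights.
\end{proof}

\subsection{The Chow $t$-structure}
We use a cellular version of the $t$-structure of \cite{BKWX}. Its connective
part is generated by the spheres $S^{2j,j}$ for all $j\in\Z$. We write
$\tau^c$ for its truncations. The functor $\tau^c_{\geq0}$ is lax symmetric
monoidal, and $\tau^c_{\geq0}Z=0$ exactly when $\pi_{*,*}Z$ lies in negative
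Chow degrees. Smashing with a finite complex of spheres $S^{2j,j}$ is
$t$-exact, since its dual is again such a complex.

\begin{lemma}\label{lem:chow}
\mbox{}
\begin{enumerate}
\item If $\pi_{*,*}Z$ lies in Chow degrees $\geq0$, then $Z$ is Chow
connective.
\item The homotopy of $\tau^c_{\geq1}H$ lies in Chow degrees $\geq1$, and the
$E_\infty$-ring $\mathbf{F}=\tau^c_{\leq0}H$ has $\pi_{*,*}\mathbf{F}=\F_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z'=\tau^c_{<0}Z$. Both $MGL\wedge Z$ and $MGL\wedge\tau^c_{\geq0}Z$ have
homotopy in Chow degrees $\geq0$, so $MGL\wedge Z'$ does too. Its homotopy
also lies in negative Chow degrees, because $MGL$ has cells $S^{2j,j}$. So
$MGL\wedge Z'=0$, and $Z'\simeq\Sigma^{-1}(MGL/S^{0,0})\wedge Z'$. This
equivalence lowers any upper bound on the Chow degrees of $\pi_{*,*}Z'$ by
one, so $Z'=0$.

For (2), the $H$-module $\tau^c_{\geq1}H$ is a retract of
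$H\wedge\tau^c_{\geq1}H$, whose homotopy lies in Chow degrees $\geq1$.
\end{proof}

\subsection{Completion}
Let $\widehat Z=\Tot(H^{\bullet+1}\wedge Z)$. If $Z/(2,\eta)$ is bounded below
in the homotopy $t$-structure, then $\widehat Z$ is the $(2,\eta)$-completion
of $Z$ \cite[Theorem 2.3]{BO}. (The assumption there that $2$ is invertible is
used only for Theorem \ref{thm:BH}.) In particular, the map from the sphere to
its completion $\widehat S$ is an $H$-equivalence.

\begin{lemma}\label{lem:cells}
Suppose that $H\wedge Z$ is a free $H$-module on classes of bidegrees
$(s_i,w_i)$, whose coweights $c_i$ are nondecreasing and tend to infinity.
Then $\widehat Z$ is the colimit of a sequence $0=Z_0\to Z_1\to\cdots$ with
$Z_i/Z_{i-1}\simeq\Sigma^{s_i,w_i}\widehat S$.
\end{lemma}

\begin{proof}
Suppose given an $\widehat S$-module map $Z_{i-1}\to\widehat Z$ for which
$H\wedge Z_{i-1}\to H\wedge Z$ is the inclusion of the first $i-1$ summands.
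Let $N$ be the sum of the others. Then $\widehat Z/Z_{i-1}$ is the limit of a
tower with layers $\Sigma^{-m}N\wedge(H/S^{0,0})^{\wedge m}$ for $m\geq0$. By
Theorem \ref{thm:BH}, these have homotopy in coweights $\geq c_i$. So the
$i$th generator lifts to $\widehat Z/Z_{i-1}$, which defines $Z_i$. Moreover,
$\widehat Z/Z_{i-1}$ has homotopy in coweights $\geq c_i-1$, so the colimit is
$\widehat Z$.
\end{proof}

\section{A sheaf of motivic elliptic spectra}\label{sctn:sheaf}

In this section, we attach a sheaf on $\Mbar$ to any formal group over a
connective $E_\infty$-ring. We then apply the construction to algebraic
cobordism.

\subsection{Flatness}
For a connective $E_\infty$-ring $R$, let $\calM_{ell}(R)$ and $\calM_{fg}(R)$
be the spaces of strict elliptic curves and of one-dimensional formal groups
over $R$, in the sense of Lurie. On discrete rings they agree with the
classical stacks $M_{ell}$ and $M_{fg}$. We need the following results.
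\begin{enumerate}
\item[(a)] $\calM_{ell}$ is a spectral Deligne--Mumford stack, locally almost
of finite presentation over $\Sph$ \cite[Section 2.4]{EC1}.
\item[(b)] If $p$ is nilpotent in $\pi_0R$, then lifting an elliptic curve
from $\pi_0R$ to $R$ is equivalent to lifting its $p$-divisible group. The
formal group of the curve is the identity component of the $p$-divisible group
\cite[Sections 7.1 and 7.4]{EC2}.
\item[(c)] Over such $R$, the identity component functor is fully faithful on
connected $p$-divisible groups \cite[Section 2.3]{EC2}. Also $\mu_{p^\infty}$
is rigid, being dual to an \'etale group.
\item[(d)] The spectral deformations of $\mu_{p^\infty}\oplus\Q_p/\Z_p$ over
an algebraically closed field are parametrized by $\hGm$
\cite[Section 6.2]{EC2}.
\item[(e)] Spectral deformation rings of $p$-divisible groups become discrete
after inverting $p$ \cite[Section 6.3]{EC2}.
\end{enumerate}
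The homotopy sheaves of $\calM_{ell}$ are coherent by (a). Hence (b) and (e)
imply that $\calM_{ell}\otimes\Q$ is classical.

\begin{prop}\label{prop:flat}
The maps $\calM_{ell}\to\calM_{fg}$ and $\hGm\colon\Spec\Sph\to\calM_{fg}$ are
affine and flat.
\end{prop}

\begin{proof}
We first show that $\calM_{fg}$ has affine diagonal. Consider two pointed
formal hyperplanes over $R$, the first with coalgebra $K$ and the second with
ring of functions $O$. Pointed maps between them over an $R$-algebra $R'$ are
augmentation-preserving $R$-algebra maps $O\to\map_R(K,R')$. As a functor of
connective $R'$, this is accessible and preserves limits, so it is
corepresentable. The functor of isomorphisms between two formal groups is a
limit of such functors, so it is corepresentable too.

It follows that the fiber of either map over a formal group $G$ over $R$ is a
spectral Deligne--Mumford stack. Its truncation is the classical fiber, which
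is affine and flat over $\pi_0R$. So the fiber is $\Spec R'$, and it remains
to show that $R'\otimes_R\pi_0R$ is discrete. We may assume that $R$ is
discrete and, working locally, that $R=L$.

An $L$-module vanishes if its base changes to $L\otimes\Q$, $(L/p)[v_1^{-1}]$,
$(L/(p,v_1))[v_2^{-1}]$, and $L/(p,v_1,v_2)$ vanish for all $p$. We apply this
to $\tau_{\geq1}R'$, whose formation commutes with these base changes because
$\pi_0R'$ is flat. In the last case the fiber is empty. In the other cases,
$G$ becomes constant on a faithfully flat cover by Lazard's theorem. So we may
assume that $R$ is an algebraically closed field $k$.

Over $\Q$-algebras, formal groups are equivalent to their Lie algebras. So in
characteristic zero, $\Spec R'$ is a $GL_1$-torsor over a classical stack, and
$R'$ is discrete.

In characteristic $p$, the classical fiber is pro-\'etale over a height
stratum of $M_{ell}\otimes k$ or over $k$, so it has Noetherian local rings.
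It therefore suffices to show that the cotangent complex of $R'\to\pi_0R'$
vanishes at every point. After extending $k$, we may take a $k$-point. It is
enough that the deformation functor of this point, on Artinian
$E_\infty$-algebras over $k$, be pro-represented by a discrete power series
ring. For $\Spec\Sph$ and for a supersingular curve, this functor is trivial
by (b) and (c). For an ordinary curve, the identification of the formal group
with $G$ deforms uniquely by (c). So the functor is $\hGm$ by (b) and (d), and
it is pro-represented by $k[[t]]$.
\end{proof}

\subsection{The cusp}
Let $\Sph[[q]]$ be the $q$-completion of $\Sigma^\infty_+\mathbb{N}$, and let
$\Sph((q))=\Sph[[q]][q^{-1}]$. Both are flat over $\Sph$.

\begin{lemma}\label{lem:tate}
The Tate curve, with the identification of its formal group with $\hGm$, lifts
from $\Z((q))$ to $\Sph((q))$.
\end{lemma}

\begin{proof}
Let $\Spec R'$ be the fiber of $\calM_{ell}$ over $\hGm$. We must lift a map
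$R'\to\Z((q))$. Each higher homotopy group of $\Sph((q))$ has finite exponent.
So it suffices to lift the map to $\Sph((q))^\wedge_p$ for each $p$.

The element $q$ is a point of the strict multiplicative group. The
$p^n$-torsion of $\Gm/q^\Z$ is a finite flat extension of $\Z/p^n$ by
$\mu_{p^n}$. These extensions form a $p$-divisible group over $\Sph((q))$ that
lifts the one of the Tate curve. By (b), we obtain the desired lift naturally
over every connective $\Sph((q))$-algebra in which $p$ is nilpotent. Apply
this to $\Sph((q))\wedge H\F_p^{\bullet+1}$ and totalize. Naturality along the
maps to $\Z((q))/p^n$ shows that the result lifts the given map.
\end{proof}

View $BC_2$ as the Picard groupoid of free abelian groups $I$ of rank one. It
acts compatibly on $\calM_{ell}$ and $\calM_{fg}$ by $-\otimes I$. Extending
the maps of Lemma \ref{lem:tate} equivariantly gives a $BC_2$-equivariant
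diagram
\begin{equation}\label{eq:span}
\calM_{ell}\longleftarrow\Spec\Sph((q))\times BC_2\longrightarrow
\Spec\Sph[[q]]\times BC_2
\end{equation}
over $\calM_{fg}$. Its truncation maps to $\Mbar$. An \'etale map $U\to\Mbar$
pulls back to the truncation, and then lifts uniquely to a diagram
$U_1\leftarrow U_{12}\to U_2$ that is \'etale over \eqref{eq:span}.

\begin{defn}
For a formal group $G$ over a connective $E_\infty$-ring $R$, let
$\Gamma_G(U_i)$ be the ring of functions on $U_i\times_{\calM_{fg}}\Spec R$.
Define an \'etale sheaf of $E_\infty$-algebras over $R$ by
\[
\calO_G(U)=\Gamma_G(U_1)\times_{\Gamma_G(U_{12})}\Gamma_G(U_2).
\]
\end{defn}

\begin{lemma}\label{lem:OG}
\mbox{}
\begin{enumerate}
\item If $U\to M_{fg}$ is affine, then $\calO_G(U)$ is flat over $R$, and its
$\pi_0$ is the ring of functions on $U\times_{M_{fg}}\Spec\pi_0R$.
\item For such $U$ and for $U=\Mbar$, the formation of $\calO_G(U)$ commutes
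with base change in $R$.
\item There is an equivalence $\calO_{G\otimes I}(\Mbar)\simeq\calO_G(\Mbar)$,
natural in $R$, $G$, and $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $g\colon\Spec\Z[[q]]\times BC_2\to\Mbar$ is affine and flat, and it is
an isomorphism over the divisor $\Delta=0$. So
\[
0\to\calO\to\calO[\Delta^{-1}]\oplus g_*\calO\to g_*\calO[\Delta^{-1}]\to0
\]
is an exact sequence of flat sheaves on $\Mbar$, and it stays exact after any
pullback. The three rings $\Gamma_G(U_i)$ are flat over $R$ by Proposition
\ref{prop:flat}. This proves (1). Part (2) follows, using the cover by $c_4$
and $\Delta$ for $\Mbar$. Part (3) is the equivariance of \eqref{eq:span}.
\end{proof}

A complex periodic $E_\infty$-ring $E$ has a Quillen formal group $G_E$ over
$\tau_{\geq0}E$ \cite[Section 4.1]{EC2}. Write
$F_E(U)=E\otimes_{\tau_{\geq0}E}\calO_{G_E}(U)$. Let $MP$ be any $E_\infty$
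form of periodic complex cobordism.

\begin{lemma}\label{lem:top}
There is an $E_\infty$-map $E\wedge\Tmf\to F_E(\Mbar)$, natural in $E$, that
is an equivalence if $E$ admits an $MP$-algebra structure.
\end{lemma}

\begin{proof}
Consider the sheaf $\calO^{top}=\Tot F_{MP^{\bullet+1}}$. For affine $U$,
Lemma \ref{lem:OG} identifies the cosimplicial homotopy groups with the
\v{C}ech complex of $\omega^*$ for a flat cover of $U$. So $\calO^{top}(U)$ is
even with $\pi_{2n}=\Gamma(U,\omega^n)$. By descent, its formal group is
naturally that of the curve over $U$. These properties characterize the
Goerss--Hopkins--Miller sheaf \cite[Theorem A]{Davies}, so
$\calO^{top}(\Mbar)\simeq\Tmf$.

By flat descent, $F_E\simeq\Tot F_{E\wedge MP^{\bullet+1}}$, which receives a
natural map from $\calO^{top}$. The map $MP\wedge\calO^{top}(U)\to F_{MP}(U)$
is an isomorphism on homotopy for affine $U$. It is then an equivalence for
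$\Mbar$, because global sections on $\Mbar$ commute with smash products
\cite[Theorems 4.14 and 7.2]{MM}. The general case follows by base change.
\end{proof}

\subsection{Descent along algebraic cobordism}
Let $P=\bigvee_n\Sigma^{2n,n}MGL$, which is an $E_\infty$-algebra over $MGL$
\cite[Section 16]{norms}. Let $R^n=\map(S^{0,0},P^{n+1})$, where $P^{n+1}$ is
a smash power. By periodicity, cellular $P^{n+1}$-modules are equivalent to
$R^n$-modules as a symmetric monoidal $\infty$-category. By \eqref{eq:MGL},
the rings $R^n$ are connective, and $\pi_0R^\bullet$ presents $M_{fg}$.

The motivic space $B\Gm\simeq\mathbb{P}^\infty$ is a strict abelian group
object. Its $P^{n+1}$-homology is a free $R^n$-module, and on $\pi_0$ it is
the coalgebra dual to a power series ring. As in the topological case, it
therefore defines a formal group $G^n$ over $R^n$, compatibly in $n$. Put
\[
\calO^\bullet(U)=P^{\bullet+1}\otimes_{R^\bullet}\calO_{G^\bullet}(U).
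\]

A Landweber exact graded $L$-algebra $R_*$ has an associated cellular
$MGL$-module $E(R_*)$, representing $R_*\otimes_LMGL_{*,*}(-)$ \cite{NSO}. The
$P$-module $P\wedge E(R_*)$ is flat. Its $\pi_0$ is the comodule
$MU_*MU\otimes_LR_*$, which corresponds to the affine map
$[\Spec R_*/\Gm]\to M_{fg}$.

\begin{lemma}\label{lem:landweber}
Let $R_*$ be countable and Landweber exact. Let $N^\bullet$ be a cartesian
$P^{\bullet+1}$-module such that $N^0$ is flat and
$\pi_0N^0\cong MU_*MU\otimes_LR_*$ as comodules. Then
$N^\bullet\simeq P^{\bullet+1}\wedge E(R_*)$ and $\Tot N^\bullet\simeq E(R_*)$.
\end{lemma}

\begin{proof}
The spectrum $E(R_*)$ is a retract of the $P$-module
$E'=P\wedge_{MGL}E(R_*)$. Maps $N^\bullet\to P^{\bullet+1}\wedge E'$
correspond to $P$-linear maps $N^0\to E'$. Likewise, comodule maps
$\pi_0N^0\to\pi_0(P\wedge E')$ correspond to $L$-linear maps
$\pi_0N^0\to\pi_0E'$. By Lazard's theorem, $N^0$ is a sequential colimit of
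finite free modules. So every such $L$-linear map is realized, by the Milnor
sequence.

Passing to the retract, we realize the given isomorphism by a map
$N^\bullet\to P^{\bullet+1}\wedge E(R_*)$. It is an equivalence by flatness.
Finally, a retract of a $P$-module is the totalization of its $P$-resolution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sheaf}]
Take $U\mapsto\Tot\calO^\bullet(U)$, and apply Lemmas \ref{lem:OG} and
\ref{lem:landweber}.
\end{proof}

\section{Global sections}\label{sctn:T}

Let $\Lambda$ be one of $\Z_{(2)}$, $\Z_{(3)}$, and $\Z[1/6]$. We study the
$E_\infty$-ring
\[
T=\Tot\left(\calO^\bullet(\Mbar)\otimes\Lambda\right)
\]
by smashing it with a finite complex. We usually omit $\Lambda$ from the
notation.

\subsection{A finite complex}
Let $V_n$ be the fiber of the composite
\[
\mathrm{Th}_{\mathbb{P}^{n+1}}(-\calO(1))\to\Sigma^\infty\mathbb{P}^n_+\to
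S^{0,0},
\]
where the first map is the purity map for a hyperplane. It has one cell
$S^{2j,j}$ for each $j\in\{-1,1,2,\ldots,n\}$. We use idempotents of symmetric
groups, a method of J.~Smith that was applied over $\R$ in \cite{BGL}. Let $e$
be a primitive idempotent in the factor $M_2(\Z_{(2)})$ of
$\Z_{(2)}[\Sigma_3]$, and let $e'\in\Z_{(3)}[\Sigma_2]$ be the symmetrizer.

\begin{defn}
Define a $\Lambda$-local spectrum $D$ and a graded ring $MF$ as follows, where
the subscript of a generator is its weight.
\[
\begin{array}{lll}
\Lambda&D&MF\\ \hline
\Z_{(2)}&\Sigma^{2,1}e(V_2^{\wedge3})_{(2)}&\Lambda[a_1,a_3]\\
\Z_{(3)}&\Sigma^{4,2}e'(V_1^{\wedge2})_{(3)}&\Lambda[a_2,a_4]\\
\Z[1/6]&S^{0,0}[1/6]&\Lambda[c_4,c_6]
\end{array}
\]
The rings $MF$ are the $\Lambda$-local homotopy of $\tmf_1(3)$, $\tmf_1(2)$,
and $\tmf$.
\end{defn}

On $\Lambda$-local objects, $-\wedge D$ commutes with limits and with Chow
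truncations. The module $MGL\wedge D$ is a finite sum of
$(2j,j)$-suspensions of $MGL\otimes\Lambda$, one of which has $j=0$.

\begin{lemma}\label{lem:D}
\mbox{}
\begin{enumerate}
\item $rD$ has even cells in dimensions between $0$ and $12$, and
$MU_*(\tmf\wedge rD)$ is $MU_*MU\otimes_LMF$ as an $MU_*\tmf$-module in
comodules.
\item For $\Lambda=\Z_{(2)}$, the spectrum $\Phi\Rea D$ has cells in
dimensions between $0$ and $6$, and it is $K(1)$-acyclic.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof, Steenrod algebras are classical. The cohomology $N$ of
$\Phi\Rea V_2$ is a quotient of that of $\R P_{-1}^2$. It has basis
$y_{-1},y_1,y_2$, with $\Sq^2y_{-1}=y_1$ and $\Sq^1y_1=y_2$. Its Margolis
homology is one-dimensional for both $Q_0$ and $Q_1$. The same then holds for
$N^{\otimes3}$, and $e$ acts on these lines by zero. So $eN^{\otimes3}$ is
free over $A(1)$. It has dimension $8$ and starts in degree $-1$. Thus
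$H^*\Phi\Rea D\cong A(1)$, which implies (2).

The same computation with degrees doubled gives $H^*rD\cong A(2)\sslash E(2)$
over $A(2)$. Hence $H^*(\tmf\wedge rD)\cong A\sslash E(2)$. The $\tmf$-algebra
$\tmf_1(3)$ is even and has this cohomology as well \cite{LN}. Its unit
extends over $rD$. The resulting map $\tmf\wedge rD\to\tmf_1(3)_{(2)}$ is onto
in cohomology, so it is an equivalence.

At $3$, the complex $rD$ has cells in dimensions $0$, $4$, and $8$, joined by
$P^1$. This determines it, and $\tmf\wedge rD\simeq\tmf_1(2)_{(3)}$ by
\cite{Mathew}. In all three cases, $\tmf\wedge rD$ is an even ring spectrum
with homotopy $MF$, which gives (1).
\end{proof}

\subsection{Slices and realization}

\begin{defn}
Let $B=f_0(T\wedge D)$, and let $C$ be the cofiber of $B\to T\wedge D$.
\end{defn}

\begin{prop}\label{prop:slices}
\mbox{}
\begin{enumerate}
\item $T\wedge D$ is the pullback of $E(MF[c_4^{-1}])$ and
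$E(MF[\Delta^{-1}])$ over $E(MF[(c_4\Delta)^{-1}])$, and
$P^{\bullet+1}\wedge T\simeq\calO^\bullet(\Mbar)\otimes\Lambda$.
\item For $n\geq0$, we have $f_nB\in\Sigma^{-1}\calP_n$ and
$s_nB\simeq\Sigma^{2n,n}H\Z\otimes MF_n$.
\item $C$ is a sequential colimit of finite extensions of the spectra
$\Sigma^{2n-1,n}H\Lambda$ with $n\leq-4$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $U\subset\Mbar$ be the locus where $c_4$, $\Delta$, or $c_4\Delta$ is
invertible. The corresponding localization of $MF$ is Landweber exact. By
Lemmas \ref{lem:OG} and \ref{lem:D}, Lemma \ref{lem:landweber} applies to
$\calO^\bullet(U)\wedge D$. This proves the first claim of (1). It also proves
the second claim after smashing with $D$, which suffices because $P\wedge D$
is free.

Let $E=E(R_*)$ be one of the three spectra in (1). Then $f_nE\in\calP_n$, and
the weight $n$ homotopy of $s_nE$ is naturally $\pi_{2n,n}E=R_n$, placed in
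degree $2n$. Indeed, these properties hold for $P$ by \eqref{eq:MGL}. They
pass to the flat module $P\wedge E$, and then to its retract $E$.

So the weight $n$ homotopy of $s_n(T\wedge D)$ is computed by the complex
\[
MF[c_4^{-1}]\oplus MF[\Delta^{-1}]\to MF[(c_4\Delta)^{-1}].
\]
The radical of $(c_4,\Delta)$ is the ideal of the two polynomial generators.
Hence the kernel is $MF$. The cokernel is free on the monomials in which both
exponents are negative, and these have weight $\leq-4$. Now apply Lemma
\ref{lem:slice}.
\end{proof}

\begin{prop}\label{prop:ReT}
\mbox{}
\begin{enumerate}
\item As an $E_\infty$-ring with $C_2$-action, $rT$ is $\Tmf\otimes\Lambda$
with the trivial action.
\item $\Rea(T\wedge D)$ is Borel complete.
\item $\Rea B\to\Rea(T\wedge D)$ is a connective cover of $C_2$-spectra, also
after completion at a prime.
\end{enumerate}
\end{prop}

\begin{proof}
The realization of $B\Gm$ is $K(I,2)$, where $I$ is $\Z$ with the sign action.
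So realization takes $G^n$ equivariantly to $G_{rP^{n+1}}\otimes I$.
Proposition \ref{prop:slices}(1), Lemma \ref{lem:OG}(3), and the naturality in
Lemma \ref{lem:top} give an equivariant equivalence of cosimplicial
$E_\infty$-rings
\[
rP^{\bullet+1}\wedge rT\simeq rP^{\bullet+1}\wedge\Tmf\otimes\Lambda,
\]
with trivial action on $\Tmf$. Now $rT\wedge rD$ is a finite limit of
$MU$-modules. By the thick subcategory theorem, $rT$ is $MU$-nilpotent. The
same holds for $\Tmf\otimes\Lambda$ \cite{MM}. Totalizing proves (1).

For (2), let $E$ be one of the spectra in Proposition \ref{prop:slices}(1).
The geometric fixed points and the Tate construction of $\Rea E$ are modules
over $\Phi\Rea MGL=MO$. Some element of the ideal $(2,v_1,v_2)$ acts
invertibly on $E$, while this ideal maps to zero in $\pi_*MO$. So both modules
vanish, and $\Rea E$ is Borel complete.

For (3), $\Rea B$ is connective because $f_1B\in\Sigma^{-1}\calP_1$ and
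$s_0B=H\Lambda$. For $n\leq-4$, the homotopy Mackey functors of
$\Rea\Sigma^{2n-1,n}H\Lambda$ lie in degrees $\leq n-1$. So those of $\Rea C$
lie in degrees $\leq-5$, and completion raises this bound by at most one.
\end{proof}

\section{Truncation after realization}\label{sctn:real}

In this section, $p$ is $2$ or $3$, and $\Lambda=\Z_{(p)}$. Classical and
equivariant spectra are implicitly $p$-completed.

\subsection{A realization functor}
The $p$-complete Betti realization of a motivic spectrum over $\Q$ is the
geometric stalk of its \'etale realization \cite{Bachmann}. So the absolute
Galois group of $\Q$ acts on the symmetric monoidal functor $r$. Choose an
element $\sigma$ that fixes $\zeta_p$. We require that $\sigma$ move $\sqrt2$
if $p=2$, and that it move both $\zeta_9$ and $\sqrt[3]{3}$ if $p=3$.

\begin{defn}
Let $\calD$ be the $\infty$-category of $p$-complete genuine $C_2$-spectra
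equipped with an automorphism $\psi$ of the underlying spectrum. No
compatibility between $\psi$ and the $C_2$-action is required. Taking
$\psi=\sigma$ gives a symmetric monoidal functor $\Rea\colon\calC\to\calD$.
Let $\Sing$ be its right adjoint.
\end{defn}

A mapping spectrum in $\calD$ is the fiber of a map from the equivariant
mapping spectrum to the underlying one, namely restriction followed by
$\psi-1$. In particular, $\Sing(-)/p$ preserves colimits. We abbreviate
$-\wedge\Rea D$ to $-\wedge D$.

\begin{lemma}\label{lem:fiber}
The fiber of $H\Z/p\to\Sing\Rea H\Z/p$ has homotopy in Chow degrees $\leq0$.
\end{lemma}

\begin{proof}
Since $\sigma$ fixes $\zeta_p$, there are exact sequences
\[
0\to J_{s,w}\to\pi_{s,w}\Sing\Rea H\Z/p\to
\pi^{C_2}_{s,w}H\underline{\F}_p\to0,
\]
where $J_{-1,w}=H^1(\Z;\F_p)=\F_p$ is group cohomology, and $J_{s,w}=0$ for
$s\neq-1$. In Chow degrees $\geq0$, the right-hand term is $\F_2[\rho,\tau]$
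or $\F_3[\tau^2]$.

The group $H^{i,n}(\Z[1/p];\F_p)$ is \'etale cohomology for $i\leq n$
\cite{Geisser}, and it is zero for $i>n$. Passing from $\Z[1/p]$ to $\Z$
removes only the Kummer class $[p]\in H^{1,1}$, by the localization sequence.

For $p=2$, the \'etale cohomology of $\Z[1/2]$ has a basis consisting of $[2]$
and the powers of $[-1]$. So the motivic cohomology of $\Z$ has basis
$\rho^i\tau^j$ and $[2]\tau^{n-1}$ for $n\geq2$.

For $p=3$, the ring $\Z[1/3,\zeta_3]$ has trivial Picard and Brauer groups,
and its units modulo cubes have basis $\zeta_3$ and $3$. So the motivic
cohomology of $\Z$ consists of $\F_3[\tau^2]$ and one class in $H^{1,n}$ for
each $n\geq2$. This class is a twist of $[\zeta_3]$ or $[3]$, according to the
parity of $n$.

In both cases, the extra classes in $H^{1,n}$ vanish over $\R$ and are nonzero
on $\sigma$. So they generate $J_{-1,-n}$. Hence the map is injective on
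homotopy, and its cokernel in Chow degrees $\geq0$ is $J_{-1,-1}$. This group
has Chow degree $1$.
\end{proof}

\subsection{The real place}
Let $p=2$, and let $Y=\tmf^{tC_2}$ for the trivial action. The Tate-valued
Frobenius $\varphi\colon\tmf\to Y$ is an $E_\infty$-map. It is natural in the
ring, and on $\pi_0$ it is given by the total power operation
\cite[Section IV.1]{NS}.

\begin{defn}
Let $W$ be the pullback of the diagram of $E_\infty$-rings
\[
Y\longrightarrow\LK Y\overset{\varphi}{\longleftarrow}\LK\tmf.
\]
\end{defn}

\begin{prop}\label{prop:gap}
The groups $\pi_kW$ vanish for $-6\leq k\leq-1$.
\end{prop}

\begin{proof}
Bailey and Ricka \cite{BR} give an equivalence of spectra
\begin{equation}\label{eq:BR}
Y\simeq\prod_{i\in\Z}\Sigma^{8i}ko.
\end{equation}
So $\LK Y$ is obtained by inverting the Bott element and completing. Also
$\LK\tmf$ is a completed sum of copies of $KO$, with
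$\pi_0=\Z_2[j^{-1}]^\wedge_2$ \cite{tmfbook}.

Thus each of the three spectra has torsion-free $2$-complete homotopy in
degrees divisible by $4$, and none in degrees $3,5,6,7$ modulo $8$. In each,
multiplication by $\eta^2$ and the Toda bracket $\langle-,\eta,2\rangle$ give
isomorphisms $\pi_{-8}/2\cong\pi_{-6}\cong\pi_{-4}/2$. Consider the maps
\[
\theta_k\colon\pi_kY\oplus\pi_k\LK\tmf\to\pi_k\LK Y.
\]
We need $\theta_0$ to be onto, and $\theta_{-4}$ and $\theta_{-6}$ to be
bijective. So it suffices to show that, modulo $2$, the map $\theta_0$ is onto
and $\theta_{-8}$ is bijective.

Let $N_k=(\pi_{8k}Y)/2=\pi_{8k}(Y/2)$. The Adams self-map acts on the graded
ring $N_*$ as multiplication by the image $\beta\in N_1$ of $v_1^4$. By
\eqref{eq:BR}, the map $\beta\colon N_{k-1}\to N_k$ is injective with cokernel
$\F_2$, and $N_0$ is complete for the subgroups $\beta^nN_{-n}$.

Eight copies of the sign representation form a string bundle on $BC_2$. By the
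string orientation \cite{AHR}, its Euler class is a unit $u\in\pi_{-8}Y$. Put
$z=\beta u$. We conclude that
\[
N_0=\F_2[[z]],\qquad\beta N_{-1}=z\F_2[[z]],\qquad(\pi_0\LK Y)/2=\F_2((z)).
\]
After multiplication by $\beta$, the reduction of $\theta_{-8}$ becomes the
map
\[
z\F_2[[z]]\oplus\F_2[j^{-1}]\to\F_2((z))
\]
given by the inclusion and $\varphi$. Both claims therefore follow if
$\varphi(j^{-1})$ has $z$-adic valuation $-1$.

Let $E$ be the Morava $E$-theory of the curve $y^2+axy+y=x^3$ over
$\Z_2[[a]]$. It is an $E_\infty$-algebra over $\tmf$. Rezk \cite{Rezk} shows
that
\[
E^0BC_2/(\mathrm{transfer})=\Z_2[[a]][d]/(d^3-ad-2),
\]
where $d$ is an Euler class, and that the total power operation takes $a$ to
$a^2+3d-ad^2$. So $(\pi_0\LK E^{tC_2})/2=\F_2((d))$, and in this field
$a=d^2$ and $\varphi(a)=d$.

Consider the induced ring map $\F_2((z))\to\F_2((d))$. Up to units of
$\F_2[[d]]$ and powers of the periodicity class, $\beta$ maps to $a^4=d^8$ and
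$u$ maps to $d^4$. So the image of $z$ has valuation $12$. Units of
$\F_2[[z]]$ are infinitely $3$-divisible, so their images have valuation $0$.
Hence the map multiplies valuations by $12$. For our curve,
$j^{-1}\equiv(a^3+1)/a^{12}$ modulo $2$. So $\varphi(j^{-1})$ maps to
$(d^3+1)/d^{12}$, which has valuation $-12$.
\end{proof}

\subsection{A connective ring in $\calD$}

\begin{defn}
Let $\bt$ be the $E_\infty$-ring in $C_2$-spectra whose underlying ring is
$\tmf$ with trivial action, and whose geometric fixed points are as follows.
If $p=2$, then $\Phi\bt=\tau_{\geq0}W$, with its map to $\tmf^{tC_2}$. If
$p=3$, then $\Phi\bt=0$.
\end{defn}

Proposition \ref{prop:ReT}(1) gives a map
$\bt\to\tmf^h\to\Tmf^h\simeq(\Rea T)^h$. The automorphism $\psi$ of
$rT=\Tmf$ induces one of its connective cover $\tmf$. With this automorphism,
$\bt\to(\Rea T)^h$ is a map of $E_\infty$-rings in $\calD$.

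\begin{prop}\label{prop:t}
In $\calD$, the map $\bt\wedge D\to(\Rea T)^h\wedge D$ is equivalent to
$\Rea B\to\Rea(T\wedge D)$.
\end{prop}

\begin{proof}
The targets agree by Proposition \ref{prop:ReT}(2). By Proposition
\ref{prop:ReT}(3), it suffices to show that the first map is a connective
cover, since connective covers inherit $\psi$ uniquely. Its source is
connective. We show that its cofiber has homotopy in negative degrees.

The cofiber of $\tmf^h\wedge D\to\Tmf^h\wedge D$ is Borel complete, with
underlying homotopy in degrees $\leq-21+12$. This settles $p=3$, where
$\bt=\tmf^h$.

For $p=2$, the cofiber of $\bt\to\tmf^h$ has trivial underlying spectrum. Its
geometric fixed points are an extension of $Y/W$ by $\tau_{<0}W$. The spectrum
$Y/W$ is $K(1)$-local, so its smash product with $\Phi\Rea D$ vanishes by
Lemma \ref{lem:D}(2). By Proposition \ref{prop:gap}, the spectrum
$\tau_{<0}W\wedge\Phi\Rea D$ has homotopy in degrees $\leq-7+6$.
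\end{proof}

\section{Motivic modular forms}\label{sctn:mmf}

We construct $\mmf$ at $2$, at $3$, and away from $6$, and then glue.
Completions are written explicitly again.

\begin{defn}
For $p\in\{2,3\}$, define $E_\infty$-rings
\[
\widetilde X_p=T^\wedge_p\times_{\Sing(\Rea T)^h}\Sing\bt,\qquad
X_p=\tau^c_{\geq0}\widetilde X_p.
\]
For $\Lambda=\Z[1/6]$, let $X_0$ be the $E_\infty$-ring $B=f_0T$.
\end{defn}

\begin{prop}\label{prop:X}
There are equivalences $X_p\wedge D\simeq B^\wedge_p$, and $E_\infty$
equivalences $(rX_p)^\wedge_p\simeq\tmf^\wedge_p$ and $rX_0\simeq\tmf[1/6]$.
The map $X_2\to\widehat X_2$ is an equivalence after smashing with $D$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:t},
\[
\widetilde X_p\wedge D\simeq
(T\wedge D)^\wedge_p\times_{\Sing\Rea(T\wedge D)}\Sing\Rea B.
\]
This receives a map from $B^\wedge_p$, whose cofiber $K$ is the fiber of
$C^\wedge_p\to\Sing\Rea C$. By Proposition \ref{prop:slices}(3) and Lemma
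\ref{lem:fiber}, the homotopy of $K/p$ lies in Chow degrees $\leq-1$. The same
holds for $K$, because $K$ is $p$-complete. On the other hand, $B^\wedge_p$ is
Chow connective by Proposition \ref{prop:slices}(2) and Lemma
\ref{lem:chow}(1). So
\[
X_p\wedge D\simeq\tau^c_{\geq0}(\widetilde X_p\wedge D)\simeq B^\wedge_p.
\]

It follows that $\Rea X_p\to\bt$ is an equivalence after smashing with $D$. By
the thick subcategory theorem, it is an equivalence on underlying spectra. The
claim about $X_0$ is Proposition \ref{prop:ReT}.

Finally, $B$ is bounded below. It is also $\eta$-complete, since it is a
finite limit of the $MGL$-modules $f_0E(R_*)$. So
$\widehat X_2\wedge D\simeq\widehat B\simeq B^\wedge_2$.
\end{proof}

Thus the first two equivalences also hold for $\widehat X_2$, and
$X_2\to\widehat X_2$ is an $H$-equivalence. Put
$X_6=\widehat X_2\times X_3$ and
$\tmf^\wedge_6=\tmf^\wedge_2\times\tmf^\wedge_3$.

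\begin{lemma}\label{lem:MGLX}
Realization induces isomorphisms
\[
MGL_{2*,*}X_0\cong MU_{2*}\tmf[1/6],\qquad
MGL_{2*,*}X_6\cong MU_{2*}(\tmf^\wedge_6).
\]
The groups $MGL_{2*+1,*}X_6$ are torsion.
\end{lemma}

\begin{proof}
Since $MGL\wedge D$ is free, it suffices to prove the corresponding statements
for $B$ or $B^\wedge_p$. Smash the slice tower with $MGL$. Its layers become
sums of $(2j,j)$-suspensions of $H\Z[1/6]$ or $H\Z^\wedge_p$. Their homotopy
vanishes in negative Chow degrees and is torsion in Chow degree $1$. In Chow
degree $0$, it maps isomorphically to the homotopy of the realized (and, for
$B^\wedge_p$, completed) layers. Both towers converge. The realized spectral
sequence degenerates because it is even. So no motivic differential hits Chow
degree $0$, and the claims follow.
\end{proof}

Recall that $H\Q$ is an idempotent summand of the rational sphere, on which
the symmetry of $S^{2,1}\wedge S^{2,1}$ is trivial \cite[Section 16.2]{CD}. It
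is a retract of $MGL\otimes\Q$. By Lemma \ref{lem:MGLX}, we may choose classes
of bidegrees $(8,4)$ and $(12,6)$ in both $H\Q\wedge X_0$ and $H\Q\wedge X_6$
that realize to $c_4$ and $c_6$.

The free $E_\infty$-algebra $H\Q[c_4,c_6]$ then maps to
$H\Q\wedge X_0=X_0\otimes\Q$. This map is an equivalence on slices, so it is
an equivalence by Proposition \ref{prop:slices}(2). Hence our classes
determine an $E_\infty$-map $X_0\to H\Q\wedge X_6$.

\begin{defn}
Let $\mmf$ be the $E_\infty$-ring $X_6\times_{H\Q\wedge X_6}X_0$.
\end{defn}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
By Proposition \ref{prop:X}, we have $r(\mmf)[1/6]\simeq\tmf[1/6]$ and
$r(\mmf)^\wedge_6\simeq\tmf^\wedge_6$. The gluing map
$\tmf[1/6]\to\tmf^\wedge_6\otimes\Q$ in the arithmetic square of $r(\mmf)$
preserves $c_4$ and $c_6$. Since $\tmf\otimes\Q$ is free on these classes, it
is homotopic to the canonical $E_\infty$-map. So $r(\mmf)\simeq\tmf$. By Lemma
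\ref{lem:MGLX}, the Mayer--Vietoris sequence identifies $MGL_{2*,*}\mmf$ with
the pullback in the arithmetic square of $MU_{2*}\tmf$.
\end{proof}

\section{Comparison over $\C$, and cohomology}\label{sctn:compare}

By construction, $\mmf^\wedge_2=\widehat X_2$, so
$H\wedge\mmf\simeq H\wedge X_2$. In this section, we write $X$ for $X_2$.

We identify $2$-complete cellular spectra over $\C$ with $\Gast S^0$-modules
in filtered spectra \cite[Theorem 6.12]{GIKR}. Recall that
$\Gamma_w\tmf=\Tot\tau_{\geq2w}(\tmf\wedge MU^{\bullet+1})$. By
\cite[Theorem 5.10]{GIKR}, the cohomology of $\Gast\tmf$ is $A\sslash A(2)$.
Dually, its homology is the $\F_2[\tau]$-subalgebra of the dual Steenrod
algebra generated by the conjugates of
\begin{equation}\label{eq:gens}
\xi_1^4,\ \xi_2^2,\ \xi_3,\ \xi_4,\ldots\quad\text{and}\quad
\tau_3,\ \tau_4,\ldots.
\end{equation}

\begin{prop}\label{prop:C}
There is an $E_\infty$-map $X_\C\to\Gast\tmf$ that is an $H$-equivalence.
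\end{prop}

\begin{proof}
Let $K$ be the constant filtered spectrum on $\tmf^\wedge_2$. It is the value
of the right adjoint of Betti realization. Proposition \ref{prop:X} gives an
$E_\infty$-map $X_\C\to K$. The map $\Gast\tmf\to K$ is an isomorphism on
homotopy in Chow degrees $\geq0$, and $X_\C$ is Chow connective. So the first
map lifts to an $E_\infty$-map $X_\C\to\Gast\tmf$. Modulo $2$, the lift is an
equivalence after inverting $\tau$.

It now suffices to show that the mod $2$ $MGL$-homology of each side is free
over $\F_2[\tau]$ on classes of Chow degree $0$. Indeed, such a module is the
part of its $\tau$-localization in Chow degrees $\geq0$. For $\Gast\tmf$, this
follows from $MGL\wedge\Gast\tmf\simeq\Gast(MU\wedge\tmf)$
\cite[Proposition 3.25]{GIKR}. For $X_\C$, the module is a retract of
$MGL_{*,*}(B_\C/2)$. The slice tower of $B$ computes the latter from
$(2j,j)$-suspensions of $\F_2[\tau]$, and there are no differentials for
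parity reasons.
\end{proof}

\begin{prop}\label{prop:free}
Over $\Z$, the $H$-module $H\wedge X$ is free, with generators in the same
bidegrees as an $\F_2[\tau]$-basis of $H_{*,*}\Gast\tmf$.
\end{prop}

\begin{proof}
Over $\C$, the Chow truncation of $H$ is $H/\tau$. So there is an
$E_\infty$-map from the pullback of $\mathbf{F}$ to $H/\tau$. For cellular
$Z$, it induces an isomorphism $\mathbf{F}_{*,*}Z\cong(H/\tau)_{*,*}Z_\C$,
because it does so for spheres by Lemma \ref{lem:chow}(2). By Proposition
\ref{prop:C}, the ring $\mathbf{F}_{*,*}X$ is $(H_{*,*}\Gast\tmf)/\tau$. By
\eqref{eq:gens}, it is generated in Chow degrees $0$ and $1$.

The fiber of $H\wedge X\to\mathbf{F}\wedge X$ has homotopy in Chow degrees
$\geq1$, since $X$ is Chow connective. So the ring map
$H_{*,*}X\to\mathbf{F}_{*,*}X$ is onto in Chow degrees $0$ and $1$, and hence
in all degrees. Lifting a basis gives a map from a free $H$-module to
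$H\wedge X$. Its cofiber $N$ has homotopy in Chow degrees $\geq0$, and
$\mathbf{F}\wedge_HN=0$. The homotopy of $N$ in its lowest Chow degree agrees
with that of $\mathbf{F}\wedge_HN$, so $N=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(3) and (4)]
There are finitely many generators in each coweight, by \eqref{eq:gens}. So
Lemma \ref{lem:cells} gives (3). It follows that $\mmf_\C/(2,\eta)$ is bounded
below. Hence the $(2,\eta)$-completion of $\mmf_\C$ is its $H$-nilpotent
completion. By Proposition \ref{prop:C}, this is the $H$-nilpotent completion
of $\Gast\tmf$. The spectrum $\Gast\tmf$ is bounded below by
\cite[Proposition 3.3]{GIKR}. It is $(2,\eta)$-complete, being a limit of
$2$-complete $MGL$-modules. So it equals its completion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
We first work over $\Z$. The operations $\Sq^1$, $\Sq^2$, and $\Sq^4$ are dual
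to $\tau_0$, $\xi_1$, and $\xi_1^2$. The only generator of $H\wedge X$ of
weight less than $4$ is the unit. Let $\iota\in H^{0,0}X$ be dual to it. The
groups $H^{1,0}$, $H^{2,1}$, and $H^{4,2}$ of $\Spec\Z$ vanish, so those of
$X$ do too. Thus we have a complex
\begin{equation}\label{eq:pres}
\Sigma^{1,0}A\oplus\Sigma^{2,1}A\oplus\Sigma^{4,2}A\to A
\overset{\iota}{\longrightarrow}H^{*,*}X\to0,
\end{equation}
whose first map is right multiplication by the three operations.

All terms are free over the cohomology of $\Spec\Z$, with finitely many
generators in each weight. Let $\mathfrak{m}$ be the ideal of cohomology
classes of $\Spec\Z$ of positive weight; the quotient by $\mathfrak{m}$ is
$\F_2$. The reduction of \eqref{eq:pres} modulo $\mathfrak{m}$ is the
reduction modulo $\tau$ of the same complex over $\C$. It is exact by
Proposition \ref{prop:C}. So $A\sslash A(2)\to H^{*,*}X$ is an isomorphism
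modulo $\mathfrak{m}$. Its target is free, so it is an isomorphism by the
graded Nakayama lemma.

The exact sequence \eqref{eq:pres} of free modules splits. It is obtained by
mapping the sequence of $H$-modules
\[
H\wedge\mmf\to H\wedge H\to
H\wedge(\Sigma^{1,0}H\vee\Sigma^{2,1}H\vee\Sigma^{4,2}H)
\]
into suspensions of $H$. Each of these modules is free on generators whose
coweights tend to infinity, so in $\calC$ it is also the product of its
summands. Maps between them therefore correspond bijectively to linear maps of
their duals. Hence the splitting is induced by $H$-module maps that satisfy
the same identities. These identities survive pullback to any scheme $S$. So
\eqref{eq:pres} is exact over $S$, with $\mmf_S$ in place of $X$.
\end{proof}

\end{document}
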